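\documentclass[a4paper,oneside,leqno,10pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label=(\arabic*),itemsep=2pt,topsep=3pt}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{miniremark}[theorem]{}

\newcommand{\R}{\mathbf{R}}
\newcommand{\HM}{\mathscr{H}}
\newcommand{\LM}{\mathscr{L}}
\newcommand{\cnt}[1]{\mathscr{C}^{#1}}
\newcommand{\oball}[2]{\mathbf{U}(#1,#2)}
\newcommand{\cyl}[2]{\mathbf{Q}(#1,#2)}
\newcommand{\Gr}{\mathbf{G}(n+1,n)}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
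\newcommand{\Der}{\mathrm{D}}
\newcommand{\fd}{\mathsf{d}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\restrict}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Clos}{Clos}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\title{Minkowski content and Brakke's inequality\\
for the Anisotropic Allen--Cahn Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of the anisotropic Allen--Cahn equation with locally bounded energy
converge, along a subsequence, to an \emph{integral} Brakke flow by anisotropic mean curvature.
This holds in every dimension, for every smooth uniformly convex norm and every smooth positive
even mobility, both of which may depend on the position. We assume neither well-prepared initial
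data nor convergence of the energies to the perimeter. In particular, critical points of the
anisotropic Allen--Cahn energy, stable or not, concentrate on stationary integral varifolds. The
monotonicity formula is replaced by a lower bound for the volume of the transition layer, which
follows from a barrier principle and a Jacobian estimate.
\end{abstract}

\section{Introduction}

In \cite{Ilm} Ilmanen proved that, as $\eps\to0$, the energy of solutions of the Allen--Cahn
equation $\partial_tu=\Delta u-\eps^{-2}W'(u)$ concentrates on a mean curvature flow in the sense
of Brakke. His theorem holds for all times, regardless of singularities and of non-uniqueness.
Soner \cite{Son} extended it to general initial data, and Tonegawa \cite{Ton} showed that the limit
has integer multiplicity. The corresponding theorem for critical points is due to Hutchinson and
Tonegawa \cite{HT}. These works depend on a \emph{monotonicity formula}. It guarantees that around
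a point where $u$ is away from the wells of $W$ there is, at every scale, at least a fixed fraction
of the energy of a flat interface.

If the surface tension depends on the direction through a norm $\phi(x,\cdot)$ on $\R^{n+1}$, the
energy density and the equation become
\begin{gather}
  e_\eps(u)=\eps\,\Phi(x,\nabla u)+\eps^{-1}W(u)\,,\qquad \Phi=\tfrac12\phi^2\,,\notag\\
  \label{eq:AC}
  \beta(x,\nabla u)\,\partial_tu=\Div\bigl(\nabla_p\Phi(x,\nabla u)\bigr)-\eps^{-2}W'(u)\,,
\end{gather}
where $\beta>0$ depends only on $x$ and on the direction of $\nabla u$. Formally the interface
moves by anisotropic mean curvature with surface tension $\phi$ and mobility $\phi/\beta$;
cf.~\cite{BP}. No monotonicity formula is available for general $\phi$; cf.~\cite{All74,CFV16}.
Comparison methods give convergence as long as the limit flow is smooth or does not fatten; see
\cite{ES,GOS,AGHMS}. Laux, Stinson and Ullrich \cite{LSU} obtained a weak solution for all times
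under the hypothesis that the energies converge to the anisotropic perimeter of the limit phase.
For critical points, De~Rosa and Pigati \cite{DP} proved convergence to an integral varifold
assuming stability or a bound on the Morse index. To our knowledge the anisotropic versions of the
theorems of Ilmanen, Tonegawa, and Hutchinson and Tonegawa, in which no such hypothesis appears,
have remained open.

There has recently been much progress for sharp interfaces. Anisotropic Michael--Simon inequalities
for varifolds were proved in \cite{FT,DGPR}; see \cite{DFT} for the regularity theory. Antonini,
De~Rosa, Morini and Stuvard \cite{ADMS} constructed anisotropic Brakke flows by elliptic
regularization. We do not use these results. For \eqref{eq:AC} one does not know beforehand that
the limit of the energy is singular with respect to Lebesgue measure, or that the two terms of
$e_\eps(u)$ contribute equally to it.

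In this paper we prove convergence of \eqref{eq:AC} under the sole assumption of an energy bound.
The hypotheses on $\phi$, $\beta$ and $W$ are listed in \ref{mr:data} and solutions are defined in
\ref{def:solution}. For $z=(x,t)$ we write $\cyl z\rho=\oball x\rho\times(t-\rho^2,t]$. Our first
result takes the place of the monotonicity formula.

\begin{theorem}[Density estimate]\label{main:density}
There exists $\rho_0>0$, and for each $0<\delta<1$ there exists $c_\delta>0$, with the following
property. Suppose
\begin{gather*}
  0<\eps\le\rho\le\rho_0\,,\qquad
  \text{$u$ is a solution of \eqref{eq:AC} in a neighbourhood of $\Clos\cyl z\rho$}\,,\qquad
  |u(z)|\le1-\delta\,.
\end{gather*}
Then
\[
  \int_{\cyl z\rho}\eps^{-1}W(u)\ud\LM^{n+2}\ge c_\delta\,\rho^{n+2}\,.
\]
\end{theorem}

The idea of the proof comes from the work of Kolasi\'nski and Santilli \cite[3.1, 3.3]{KS} on
varifolds with bounded anisotropic mean curvature. Where a ball touches the support, the ball bounds
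the principal curvatures from one side and the barrier principle bounds a weighted sum of them from
the other. Hence the Jacobian of the normal map is bounded, and the measure of the contact set
controls the volume of tubes, the Minkowski content and finally the Hausdorff measure of the
support.

We apply this reasoning before passing to the limit. Write $u=q(r/\eps)$, where $q$ is the
one-dimensional transition profile, and touch $\exp(r)$ from below by rising cones with slopes
between $1$ and $1+\eps$. The equation forces the contact points into the transition layer and
bounds the Jacobian of the map that assigns to a contact point the vertex and the slope of its
cone. The slopes fill an interval of length $\eps$, so the layer has volume at least $c\,\eps$.
Contact sets of sliding barriers were used for the isotropic Allen--Cahn equation by Savin
\cite{Sav}, and our treatment of the time variable in the Jacobian is modelled on \cite{Tso}.

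We set $\sigma=\int_{-1}^1\sqrt{2W}$. The weighted varifold $V_\phi$ and the mean
$\phi$-curvature are defined in \ref{mr:varifolds}.

\begin{theorem}\label{main:flow}
Suppose
\begin{gather*}
  \text{$\Omega\subseteq\R^{n+1}$ is open}\,,\quad\text{$I\subseteq\R$ is an open interval}\,,
  \quad\eps_j\to0^+\,,\\
  \text{$u_j$ is a solution of \eqref{eq:AC} in $\Omega\times I$ with $\eps=\eps_j$}\,,\quad
  \mu^j_t=e_{\eps_j}(u_j(\cdot,t))\,\LM^{n+1}\,,\\
  \sup\nolimits_j\sup\nolimits_{t\in J}\mu^j_t(K)<\infty
  \quad\text{whenever $K\subseteq\Omega$ and $J\subseteq I$ are compact}\,.
\end{gather*}
Then there exist a subsequence, Radon measures $\mu_t$ and sets $E_t$ of locally finite perimeter
in $\Omega$ such that, with $\mu=\mu_t\ud t$, $S=\spt\mu$ and $S_t=\{x:(x,t)\in S\}$, the following
statements hold.
\begin{enumerate}
\item\label{it:conv} For every $t\in I$ we have $\mu^j_t\to\mu_t$ as Radon measures and
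  $u_j(\cdot,t)\to2\chi_{E_t}-1$ in $L^1_\loc(\Omega)$.
\item\label{it:spt} For all small $\delta>0$ the sets $\{|u_j|\le1-\delta\}$ converge to $S$ in
  $\Omega\times I$ in the sense of Kuratowski. There is $c>0$ such that
  $\mu(\Clos\cyl z\rho)\ge c\rho^{n+2}$ if $z\in S$, $0<\rho\le\rho_0$ and
  $\Clos\cyl z\rho\subseteq\Omega\times I$.
\item\label{it:equi} $\eps_j\Phi(x,\nabla u_j)-\eps_j^{-1}W(u_j)\to0$ in $L^1_\loc(\Omega\times I)$.
\item\label{it:int} For almost all $t$ there is an integral $n$-varifold $V_t$ in $\Omega$ with
  \[
    \mu_t=\sigma\|(V_t)_\phi\|\qquad\text{and}\qquad\HM^n\restrict S_t\le\|V_t\|\,.
  \]
  Up to $\HM^n$ null sets, its multiplicity is odd on $\partial^*E_t$ and even elsewhere. It has a
  mean $\phi$-curvature $\bh(\cdot,t)$, which is parallel to the unit normal $\nu(\cdot,t)$ of
  $V_t$, and $\bh\in L^2_\loc(\mu)$.
\item\label{it:brakke} Let $\bv=\nabla_p\Phi(x,\bh)/\beta(x,\nu)$. If $t_1<t_2$ belong to $I$ and
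  $0\le\zeta\in\cnt2_c(\Omega\times I)$, then
  \[
    \int\zeta(\cdot,t_2)\ud\mu_{t_2}-\int\zeta(\cdot,t_1)\ud\mu_{t_1}
    \le\int_{t_1}^{t_2}\!\!\int\Bigl(\partial_t\zeta+\nabla\zeta\bullet\bv
    -\zeta\,\frac{\phi(x,\bh)^2}{\beta(x,\nu)}\Bigr)\ud\mu_t\ud t\,.
  \]
\item\label{it:transport} If $t_1<t_2$ belong to $I$, $\zeta\in\cnt1_c(\Omega)$ and $\nu_{E_t}$ is
  the exterior normal of $E_t$, then
  \[
    \int_{E_{t_2}}\zeta-\int_{E_{t_1}}\zeta
    =\int_{t_1}^{t_2}\!\!\int_{\partial^*E_t}\zeta\;\bv\bullet\nu_{E_t}\ud\HM^n\ud t\,.
  \]
\end{enumerate}
\end{theorem}

For the Euclidean norm and $\beta=1$ we have $\bv=\bh$, and \ref{it:brakke} is Brakke's inequality.
For time-independent solutions we obtain the conclusion of \cite{DP} without a hypothesis on the
second variation.

\begin{corollary}\label{main:critical}
Suppose $\eps_j\to0^+$ and $u_j:\Omega\to(-1,1)$ are critical points of $\int e_{\eps_j}(u)$ whose
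energies are locally uniformly bounded. Then, along a subsequence,
$e_{\eps_j}(u_j)\LM^{n+1}\to\sigma\|V_\phi\|$, where $V$ is an integral $n$-varifold with
\[
  \delta_\phi V=0\qquad\text{and}\qquad\HM^n\restrict\spt\|V\|\le\|V\|\,.
\]
Moreover, $|u_j|\to1$ locally uniformly in $\Omega\smallsetminus\spt\|V\|$.
\end{corollary}

\begin{remark}
The statements are local and $\phi$, $\beta$ may depend on $x$. Hence they apply on Riemannian
manifolds, by means of charts in which the volume form is $\ud x$. If $\phi$ does not depend on
$x$, then the varifold in \ref{main:critical} satisfies the hypotheses of \cite[1.1, 1.2]{KS}. As
in the isotropic theory, multiplicities larger than one are not excluded. We do not treat surface
tensions or mobilities that fail to be even.
\end{remark}

\section{Preliminaries}

\subsection*{Notation}

\begin{miniremark}
Throughout $n\ge1$. The open Euclidean ball is $\oball x\rho$, the scalar product of vectors or of
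matrices is $\bullet$, and $\partial^*E$ is the reduced boundary of $E$. The symbols $\nabla$,
$\Der^2$ and $\Div$ refer to the space variables, and $\nabla_p$ refers to the second argument of
$\phi$ or $\Phi$. Integrals with no measure indicated are taken with respect to Lebesgue measure.
We say that $\psi$ \emph{touches $w$ from below at $z$} if $\psi(z)=w(z)$ and $\psi\le w$ on some
$\cyl z\rho$. Touching from above is defined likewise.
\end{miniremark}

\begin{miniremark}\label{mr:data}
The functions $\phi(x,p)$ and $\beta(x,p)$ are smooth for $p\ne0$, and each of their derivatives is
bounded on $\R^{n+1}\times\mathbb S^n$. Each $\phi(x,\cdot)$ is a norm, $\beta(x,sp)=\beta(x,p)$
for $s\ne0$, and for some $\Lambda\ge1$
\[
  \Lambda^{-1}\le\Der_p^2\Phi\le\Lambda\,,\qquad\Lambda^{-1}\le\beta\le\Lambda\,.
\]
The potential $W$ is smooth, positive on $(-1,1)$, and $W(\pm1)=W'(\pm1)=0<W''(\pm1)$. In
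particular $(W')^2\le CW$ on $[-1,1]$. We write
\[
  \Delta_\phi u=\Div\bigl(\nabla_p\Phi(x,\nabla u)\bigr)
  =\Der_p^2\Phi(x,\nabla u)\bullet\Der^2u+k(x,\nabla u)\,,
\]
where $k=\sum_i\partial_{x_i}\partial_{p_i}\Phi$ satisfies $|k(x,p)|\le C|p|$. Difference quotients
give the usual estimate
\begin{equation}\label{eq:H2}
  \int\zeta^2|\Der^2u|^2\le C\int\zeta^2|\Delta_\phi u|^2+C\int(\zeta^2+|\nabla\zeta|^2)|\nabla u|^2
  \qquad\text{for $u\in W^{2,2}_\loc$, $\zeta\in\cnt1_c$}\,.
\end{equation}

If $u$ solves \eqref{eq:AC} and $0<\rho\le1$, then $u(x_0+\rho x,t_0+\rho^2t)$ solves \eqref{eq:AC}
with $\eps/\rho$, $\phi(x_0+\rho x,p)$ and $\beta(x_0+\rho x,p)$ in place of $\eps$, $\phi$ and
$\beta$. We call this \emph{rescaling by $\rho$}. It preserves the bounds above. Unless a further
dependence is stated or clear from the context, constants depend only on $n$, $W$ and these bounds.
\end{miniremark}

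\begin{miniremark}\label{mr:distance}
Let $\fd$ be the Finsler distance of the dual norms of $\phi(x,\cdot)$, so that
$\Lambda^{-1}|x-y|\le\fd(x,y)\le\Lambda|x-y|$. For $\phi(x,p)=1$ let $\Gamma(x,p,\ell)$ be the point
reached at time $\ell$ by the geodesic that leaves $x$ with velocity $\nabla_p\phi(x,p)$. Short
geodesics are unique minimizers and depend smoothly on their distinct endpoints;
cf.~\cite[Chapters 5, 6]{BCS}. Hence there is $0<\rho_0\le1$ such that the following holds after
any rescaling by $\rho\le\rho_0$.
\begin{enumerate}
\item On $\{0<\fd<8\Lambda\}$ the function $\fd$ is smooth and $\phi(x,\nabla_x\fd(x,y))=1$.
\item If $\phi(x,p)=1$ and $0<\ell<8\Lambda$, then $y=\Gamma(x,p,\ell)$ if and only if
  $\fd(x,y)=\ell$ and $\nabla_x\fd(x,y)=-p$.
\item For each $s>0$ the derivatives $\Der_x^2\fd$ and $\Der\Gamma$ are bounded, independently of
  the rescaling, on $\{s\le\fd<8\Lambda\}$ and on $\{s\le\ell<8\Lambda\}$ respectively.
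\end{enumerate}
We then say that $\phi$ is \emph{normalized}. If $\phi$ does not depend on $x$, then $\fd(x,y)$ is
the dual norm of $x-y$ and $\Gamma(x,p,\ell)=x+\ell\,\nabla\phi(p)$.
\end{miniremark}

\subsection*{Anisotropic first variation and rectifiability}

\begin{miniremark}\label{mr:varifolds}
For $T\in\Gr$ with unit normal $\nu$ define the linear map $P(x,T)$ by
\[
  P(x,T)v=\frac{\nabla_p\phi(x,\nu)\bullet v}{\phi(x,\nu)}\,\nu\,.
\]
Since $\phi(x,\cdot)$ is even and strictly convex,
\begin{equation}\label{eq:P}
  \phi(x,P(x,T)v)=|\nabla_p\phi(x,\nu)\bullet v|\le\phi(x,v)\,,
  \quad\text{with equality only if $v\in T^\perp$}\,.
\end{equation}
Given an $n$-varifold $V$ in $\Omega$, we set $V_\phi=\phi(x,\nu)V$. The first variation of
$\int\phi(x,\nu)\ud V$ is
\[
  \delta_\phi V(X)=\int\Bigl((\mathbf 1-P(x,T))\bullet\Der X
  +\frac{\nabla_x\phi(x,\nu)}{\phi(x,\nu)}\bullet X\Bigr)\ud V_\phi(x,T)
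  \qquad\text{for $X\in\cnt1_c(\Omega,\R^{n+1})$}\,.
\]
We say that $V$ has \emph{mean $\phi$-curvature} $\bh$ if
$\delta_\phi V(X)=-\int\bh\bullet X\ud\|V_\phi\|$ for all such $X$.
\end{miniremark}

The next theorem extends the rectifiability theorem of \cite{DDG}.

\begin{theorem}[{cf.~\cite[Proposition 3.1]{ADHR}}]\label{thm:ADHR}
Suppose $B$ is a Radon measure on an open subset of $\R^{n+1}$ with values in the
$(n+1)\times(n+1)$ matrices, the divergence of each row of $B$ is a Radon measure, and
$\mathrm dB/\mathrm d|B|$ has rank at least $n$ at $|B|$ almost all points. Then $|B|\ll\HM^n$, and
the restriction of $|B|$ to the set where its upper $n$-density is positive is concentrated on a
countably $n$-rectifiable set.
\end{theorem}

\begin{lemma}\label{lem:tangent}
Suppose $\lambda$ is a Radon measure on an open subset of $\R^d$, $Y\in L^1_\loc(\lambda,\R^d)$, the
divergence of $Y\lambda$ is a Radon measure, and $M$ is a $\cnt1$-hypersurface. Then $Y$ is tangent
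to $M$ at $\lambda$ almost all points of $M$.
\end{lemma}

\begin{proof}
Locally $M=\{F=0\}$ with $F\in\cnt1$ and $\nabla F\ne0$. Let $\zeta\in\cnt1_c$. As $s\to0^+$ the
functions $s\,\zeta\arctan(F/s)$ tend to zero uniformly, and their gradients tend boundedly to
$\chi_M\zeta\nabla F$. Therefore $\int_M\zeta\,Y\bullet\nabla F\ud\lambda=0$.
\end{proof}

We also need a form of Allard's strong constancy lemma \cite[\S1]{All86}.

\begin{lemma}\label{lem:constancy}
Suppose $D\subseteq\R^n$ is a ball, and $h_j$ are continuous functions which are bounded in $L^1(D)$
and converge as distributions to a constant $\vartheta$. Suppose $\nabla h_j=\Div Y_j+z_j$, where
the matrix fields $Y_j$ are continuous and tend to zero in $L^1(D)$, and $z_j$ is bounded in
$L^1(D)$. Then $h_j\to\vartheta$ in measure.
\end{lemma}

\begin{proof}
For $\zeta\in\cnt\infty_c(D)$ we have $\nabla(\zeta h_j)=\Div(\zeta Y_j)+\tilde z_j$ with
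$\tilde z_j$ bounded in $L^1$. If $\mathcal N$ is the fundamental solution of the Laplacian, then
\[
  \zeta h_j=\textstyle\sum_{i,l}\partial_i\partial_l\mathcal N*(\zeta Y_j)_{il}
  +\sum_i\partial_i\mathcal N*(\tilde z_j)_i\,.
\]
The first sum tends to zero as a distribution, and also in measure by the weak type $(1,1)$
estimate of Calder\'on and Zygmund. The second sum is precompact in $L^1_\loc$, so it converges in
$L^1_\loc$ to $\zeta\vartheta$.
\end{proof}

\subsection*{Solutions and a barrier principle}

Neither $\beta$ nor $\Der^2_p\Phi$ is defined at $p=0$. There we allow all values within their
bounds.

\begin{definition}\label{def:solution}
A function $u$ with values in $(-1,1)$, defined on an open subset of $\R^{n+1}\times\R$, is a
\emph{solution} of \eqref{eq:AC} if the following conditions hold.
\begin{enumerate}
\item\label{sol:reg} $u$ and $\nabla u$ are continuous, $\partial_tu$ and $\Der^2u$ belong to
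  $L^2_\loc$, and $u$ is smooth on $\{\nabla u\ne0\}$.
\item\label{sol:ae} $b\,\partial_tu=\Delta_\phi u-\eps^{-2}W'(u)$ almost everywhere, for a Borel
  function $b$ with values in $[\Lambda^{-1},\Lambda]$ which equals $\beta(x,\nabla u)$ on
  $\{\nabla u\ne0\}$.
\item\label{sol:visc} If a smooth $\psi$ touches $u$ from below [above] at a point where
  $\nabla u=0$, then at that point
  $b_0\,\partial_t\psi-A\bullet\Der^2\psi+\eps^{-2}W'(u)\ge0$ [$\le0$] for some
  $b_0\in[\Lambda^{-1},\Lambda]$ and some symmetric matrix $A$ with $\Lambda^{-1}\le A\le\Lambda$.
\end{enumerate}
\end{definition}

\begin{miniremark}
We set
\[
  e=e_\eps(u)\,,\qquad\xi=\eps\,\Phi(x,\nabla u)-\eps^{-1}W(u)\,,\qquad
  f=\eps^{-1}W'(u)-\eps\Delta_\phi u\,,
\]
and write $e_j$, $\xi_j$, $f_j$ for these quantities along a sequence. For a solution
$f=-\eps b\,\partial_tu$. By \ref{def:solution}\ref{sol:reg} and mollification,
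$t\mapsto\int\zeta e$ is absolutely continuous for $\zeta\in\cnt1_c$, and
\begin{equation}\label{eq:energy}
  \frac{\mathrm d}{\mathrm dt}\int\zeta e=\int e\,\partial_t\zeta
  +\int\frac1b\Bigl(f\,\nabla\zeta\bullet\nabla_p\Phi(x,\nabla u)-\zeta\frac{f^2}\eps\Bigr)\,.
\end{equation}
\end{miniremark}

\begin{remark}\label{rem:solutions}
If $\beta$ is constant, or if $u$ does not depend on time, then every weak solution with values in
$(-1,1)$ satisfies \ref{def:solution}. Conditions \ref{sol:reg} and \ref{sol:ae} are the standard
interior regularity for uniformly elliptic and parabolic equations in divergence form, and
\ref{sol:visc} follows from the weak comparison principle.

For general $\beta$ such solutions arise from the usual regularization, which we recall although
it is not needed below. Take smooth initial data with values in $(-1,1)$, say on a torus, and
mollify $\Phi$ and $\beta$ in $p$ with an even kernel. On finite time intervals the maximum
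principle keeps $u$ away from $\pm1$ and bounds $\partial_tu$, uniformly in the mollification.
Hence the time slices are bounded in $\cnt{1,\alpha}\cap W^{2,2}$. A limit solves \eqref{eq:AC} on
$\{\nabla u\ne0\}$ and satisfies \ref{sol:reg} and \ref{sol:visc}. By the energy identity
$f\,\partial_tu$ converges as a distribution. So the inequalities
$f^2\le-\Lambda\eps f\,\partial_tu$ and $\eps(\partial_tu)^2\le-\Lambda f\,\partial_tu$ pass to the
limit, and they give \ref{sol:ae}.
\end{remark}

\begin{miniremark}\label{mr:r}
Let $q:\R\to(-1,1)$ solve $q'=\sqrt{2W(q)}$ with $q(0)=0$, and set $g=-q''/q'$. Since $q''=W'(q)$,
we have $g(s)\to\pm\sqrt{W''(\pm1)}$ as $s\to\pm\infty$. Thus $g$ is bounded and there are
$g_0,s_0>0$ with
\[
  g(s)\ge g_0\quad\text{and}\quad g(-s)\le-g_0\qquad\text{for $s\ge s_0$}\,.
\]
As in \cite{ESS,Ilm} we define $r$ by $u=q(r/\eps)$; it plays the role of the signed distance from
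the interface. We also set $w=\exp(r)$.
\end{miniremark}

\begin{lemma}[Barrier principle]\label{lem:barrier}
Suppose $u$ is a solution and
\[
  s=\frac{\phi(x,\nabla w)}w\,,\qquad
  H=w\Bigl(\frac{g(r/\eps)}\eps\,(1-s^2)-s^2\Bigr)\,.
\]
Then $\beta(x,\nabla w)\,\partial_tw-\Delta_\phi w=H$ on $\{\nabla w\ne0\}$. If a smooth $\psi$
touches $w$ from below at $z$, then
\[
  H\le C\bigl(|\partial_t\psi|+|\Der^2\psi|+|\nabla\psi|\bigr)\qquad\text{at $z$}\,.
\]
\end{lemma}

\begin{proof}
If $F'>0$, homogeneity gives $\Delta_\phi(F(r))=F'(r)\Delta_\phi r+F''(r)\phi(x,\nabla r)^2$. We have
$\phi(x,\nabla r)=s$. The choice $F=q(\cdot/\eps)$ turns \eqref{eq:AC} into
$\beta\,\partial_tr-\Delta_\phi r=\eps^{-1}g(r/\eps)(1-s^2)$, and $F=\exp$ gives the equation for
$w$. If $\nabla w(z)\ne0$, the inequality follows because $\nabla w=\nabla\psi$,
$\partial_tw\le\partial_t\psi$ and $\Der^2w\ge\Der^2\psi$ at $z$. If $\nabla w(z)=0$, we apply
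\ref{def:solution}\ref{sol:visc} to $q(\eps^{-1}\log\psi)$ and obtain
$b_0\,\partial_t\psi-A\bullet\Der^2\psi\ge\eps^{-1}w\,g(r/\eps)=H$.
\end{proof}

\section{The density estimate}

This section contains the proof of Theorem~\ref{main:density}. Set
\[
  R=10\Lambda^2\,,\qquad\theta=(4R)^{-n-2}\,,\qquad\eta=\theta/(4\Lambda)\,.
\]
Fix a smooth convex function $\kappa$ on $[0,\infty)$ which is constant near $0$ and satisfies
$\kappa(\ell)=\ell$ for $\ell\ge\eta$. Then $0\le\kappa'\le1$ and
$\ell\le\kappa(\ell)\le\max\{\ell,\eta\}$. Fix also a smooth function $\tau:\R\to[0,7\Lambda]$ with
$\tau=0$ on $(-\infty,-\theta^2]$ and $\tau=7\Lambda$ on $[0,\infty)$. Given a time $t_0$, our
barriers are the rounded cones
\[
  \psi_{y,a}(x,t)=\tau(t-t_0)-a\,\kappa(\fd(x,y))\,.
\]

\begin{lemma}[Basic estimates]\label{lem:basic}
There exists $L_0\ge2$ with the following property. Suppose $\phi$ is normalized,
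$0<\eps\le1/(2L_0)$, $1\le a\le1+\eps$, $u$ is a solution, and $\psi_{y,a}$ touches $w$ from below
at $z=(x,t)$. Then $r(z)\le L_0\eps$. If moreover $\fd(x,y)>\eta$, then
\[
  |r(z)|\le L_0\eps\,,\qquad\phi(x,\nabla w(z))=a\,,\qquad|\partial_tw(z)|+|\Der^2w(z)|\le C\,.
\]
\end{lemma}

\begin{proof}
Write $\psi=\psi_{y,a}$ and evaluate all functions at $z$. Since $w>0$ we have $\fd(x,y)<7\Lambda$.
By \ref{mr:distance} the function $\psi$ is smooth near $z$, and $\partial_t\psi$, $\nabla\psi$,
$\Der^2\psi$ are bounded by a constant. Hence \ref{lem:barrier} gives
\[
  H\le C_0\,,\qquad\text{where}\quad s=a\,\kappa'(\fd(x,y))\exp(-r)\,.
\]
Choose $L_0\ge\max\{2,s_0\}$ with $g_0(L_0-1)-1>C_0$. We shall use that $1-\exp(-v)\ge v/2$ for
$0\le v\le1$.

If $r>L_0\eps$, then $w\ge1$ and $s\le\exp(-(L_0-1)\eps)$, so $1-s^2\ge(L_0-1)\eps$. This gives
$H\ge g_0(L_0-1)-1>C_0$, a contradiction.

Assume now $\fd(x,y)>\eta$. Then $\phi(x,\nabla w)=a$ and $s=a\exp(-r)$. If $r<-L_0\eps$, then
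$ws^2\ge1$ and $1-s^{-2}\ge L_0\eps$, and we reach the contradiction
\[
  H=ws^2\Bigl(\frac{-g(r/\eps)}\eps\,(1-s^{-2})-1\Bigr)\ge g_0L_0-1>C_0\,.
\]
Thus $|r|\le L_0\eps$. It follows that $|1-s^2|\le C\eps$ and $|H|\le C$. As $\nabla w\ne0$, the
function $w$ is smooth near $z$ and
\[
  \beta\,(\partial_t\psi-\partial_tw)+\Der^2_p\Phi(x,\nabla w)\bullet(\Der^2w-\Der^2\psi)
  =\beta\,\partial_t\psi-\Delta_\phi\psi-H\le C\,.
\]
The number $\partial_t\psi-\partial_tw$ and the matrix $\Der^2w-\Der^2\psi$ are non-negative, so
both are bounded.
\end{proof}

\begin{lemma}\label{lem:volume}
Suppose $\phi$ is normalized and
\begin{gather*}
  L\ge L_0\,,\quad0<\eps\le1/(2L)\,,\quad
  \text{$u$ is a solution in a neighbourhood of $\Clos\cyl0R$}\,,\\
  Z=\{|r|\le L\eps\}\,,\quad0\in Z\,,\quad z_0=(y_0,t_0)\in\cyl01\,,\quad
  Z\cap\cyl{z_0}\theta=\varnothing\,.
\end{gather*}
Then $\LM^{n+2}(Z\cap\cyl0R)\ge c\,\eps$.
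\end{lemma}

\begin{proof}
We may assume $r>L\eps$ on $\cyl{z_0}\theta$. Otherwise we replace $u$ by $-u$ and $W$ by
$W(-\,\cdot)$, which changes the sign of $r$ and preserves the properties of $g$ in \ref{mr:r}. Let
\[
  \Pi=\Clos\oball{y_0}{\theta/2}\times[1,1+\eps]\,,\qquad
  O=\Clos\oball0R\times[t_0-\theta^2,0]\,.
\]
Let $K$ be the compact set of those $(x,t)\in O$ for which there is $(y,a)\in\Pi$ such that
$\psi_{y,a}(x,t)=w(x,t)$ and $\psi_{y,a}\le w$ on $O$ up to time $t$.

Every $(y,a)\in\Pi$ occurs in this way. Indeed $\psi_{y,a}\le0<w$ at time $t_0-\theta^2$, whereas
$|y|\le2$ and $a\le2$ give
\[
  \psi_{y,a}(0)\ge7\Lambda-4\Lambda>\exp(1/2)\ge w(0)\,,
\]
so there is a first time of contact.

Let $z=(x,t)\in K$ correspond to $(y,a)$. Since $w(z)>0$ we have $t>t_0-\theta^2$ and
$\fd(x,y)<7\Lambda$, whence $|x|<9\Lambda^2$. So $z\in\cyl0R$, the barrier touches $w$ from below at
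$z$, and $r(z)\le L_0\eps$ by \ref{lem:basic}. Suppose $\fd(x,y)\le\eta$. Then $|x-y_0|<\theta$ and
\[
  \tau(t-t_0)=w(z)+a\,\kappa(\fd(x,y))\le\exp(1/2)+2\eta<7\Lambda\,,
\]
so $t<t_0$. This puts $z$ in $\cyl{z_0}\theta$, where $r>L\eps$, which is impossible. Therefore
$\fd(x,y)>\eta$, all conclusions of \ref{lem:basic} hold at $z$, and $K\subseteq Z\cap\cyl0R$.

In a neighbourhood of $K$ we define the smooth maps
\[
  \mathbf a=\phi(x,\nabla w)\,,\qquad\ell=\frac{\tau(t-t_0)-w}{\mathbf a}\,,\qquad
  \mathbf y=\Gamma(x,\nabla w/\mathbf a,\ell)\,,\qquad F=(\mathbf y,\mathbf a)\,.
\]
At the point $z$ we have $\nabla w=-a\nabla_x\fd(x,y)$, $\mathbf a=a$ and $\ell=\fd(x,y)$. So
$F(z)=(y,a)$ by \ref{mr:distance}, and consequently $\Pi\subseteq F[K]$.

By \ref{lem:basic} and \ref{mr:distance} the derivatives $\partial_{x_i}F$ are bounded on $K$. The
derivative $\partial_tF$ contains $\partial_t\nabla w$, which we do not control, but only one
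component of it matters. Near $K$ we have, by \ref{mr:distance},
\[
  w+\mathbf a\,\fd(x,\mathbf y)=\tau(t-t_0)\qquad\text{and}\qquad
  \nabla w+\mathbf a\,(\nabla_x\fd)(x,\mathbf y)=0\,.
\]
We differentiate the first identity and use the second. The vector
$\omega=(\mathbf a\,(\nabla_y\fd)(x,\mathbf y),\ell)\in\R^{n+2}$ then satisfies
\[
  \omega\bullet\partial_{x_i}F=0\quad\text{for $i=1,\dots,n+1$}\,,\qquad
  \omega\bullet\partial_tF=\tau'(t-t_0)-\partial_tw\,.
\]
Since $|\omega|\ge\ell>\eta$ on $K$, we conclude that
\[
  |\det\Der F|\le\frac{|\tau'(t-t_0)-\partial_tw|}{|\omega|}\prod_{i=1}^{n+1}|\partial_{x_i}F|\le C
  \qquad\text{on $K$}\,.
\]
The area formula yields $c\,\eps=\LM^{n+2}(\Pi)\le C\LM^{n+2}(K)$.
\end{proof}

It remains to deal with the case in which the transition layer meets every small cylinder. We do
this by induction on the scale.

\subsection*{Proof of Theorem \ref{main:density}}

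Choose $L\ge L_0$ with $[-1+\delta,1-\delta]\subseteq[q(-L),q(L)]$ and set
\[
  Z=\{|r|\le L\eps\}\,,\qquad Z'=\{|r|\le(L+1)\eps\}\,,\qquad N=\max\{2LR,R/\theta\}\,.
\]
On $Z'$ the function $W(u)$ is bounded below by a positive constant depending on $L$. So it suffices
to find $c_1=c_1(L)>0$ such that
\begin{equation}\label{eq:layer}
  \LM^{n+2}(Z'\cap\cyl z\rho)\ge c_1\,\eps\rho^{n+2}
\end{equation}
whenever $z\in Z$, $\eps\le\rho\le\rho_0$ and $\Clos\cyl z\rho$ lies in the domain of $u$. We
distinguish three cases.

\emph{Case 1: $\rho\le N\eps$.} After rescaling by $\eps$, the function $u$ is bounded by $1$. By
\ref{def:solution} it satisfies, in the viscosity sense, the two parabolic Pucci inequalities with
bounded drift and bounded right-hand side. The H\"older estimate of Krylov and Safonov
(cf.~\cite{CKS}) gives $0<s<1$, depending on $L$, with $\cyl z{s\eps}\subseteq Z'$. This implies
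\eqref{eq:layer} if $c_1$ is small.

\emph{Case 2: $\rho>N\eps$ and $Z\cap\cyl{z'}{\theta\rho/R}=\varnothing$ for some
$z'\in\cyl z{\rho/R}$.} We rescale by $\rho/R$ around $z$ and note that $\eps R/\rho\le1/(2L)$.
Lemma \ref{lem:volume} gives $\LM^{n+2}(Z\cap\cyl z\rho)\ge c\,\eps(\rho/R)^{n+2}$. Again
\eqref{eq:layer} holds if $c_1$ is small. We now fix $c_1$.

\emph{Case 3: $\rho>N\eps$ and $Z$ meets $\cyl{z'}{\rho'}$ for every $z'\in\cyl z{\rho/R}$, where
$\rho'=\theta\rho/R$.} We have $\eps\le\rho'\le\rho/2$. Arguing by induction on the least integer $i$
with $\rho\le2^iN\eps$, we may assume that \eqref{eq:layer} holds for the radius $\rho'$. Take a
maximal $4\rho'$-separated set in space and times spaced by $4\rho'^2$. This gives at least
$4^{-n-2}\theta^{-n-3}$ points $z_l'\in\cyl z{\rho/R}$ for which the cylinders
$\cyl{z_l'}{2\rho'}\subseteq\cyl z\rho$ are pairwise disjoint. Choose
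$z_l\in Z\cap\cyl{z_l'}{\rho'}$. Then $\cyl{z_l}{\rho'}\subseteq\cyl{z_l'}{2\rho'}$, and therefore
\[
  \LM^{n+2}(Z'\cap\cyl z\rho)\ge4^{-n-2}\theta^{-n-3}\,c_1\,\eps\,(\theta\rho/R)^{n+2}
  =c_1\,\eps\rho^{n+2}
\]
by the choice of $\theta$. \qed

\begin{remark}
Planar solutions show that the exponent $n+2$ is optimal. If $\phi$ does not depend on $x$, then
Theorem \ref{main:density} and a change of scale show that every solution $u:\R^{n+1}\to(-1,1)$ of
$\Delta_\phi u=W'(u)$ satisfies $\liminf_{\rho\to\infty}\rho^{-n}\int_{\oball0\rho}W(u)>0$. In
\cite{CFV16} conclusions of this type are derived from a monotonicity formula, under a structural
condition on the norm.
\end{remark}

\section{Integrality}

In this section time is fixed. The set $U\subseteq\R^{n+1}$ is open, all functions $u$, $u_j$ belong
to $\cnt1(U)\cap W^{2,2}_\loc(U)$ and take values in $[-1,1]$, and $\eps\le1$. The first two lemmas
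are anisotropic versions of estimates from \cite{Chen,HT,RS}.

\begin{lemma}\label{lem:tail}
There exists $\delta_0>0$ such that for $0<\delta\le\delta_0$ and $0\le\zeta\in\cnt1_c(U)$
\[
  \int_{\{|u|\ge1-\delta\}}\zeta e\le C\delta\int\zeta e+C\eps\int\zeta f^2
  +C\eps\int|\nabla\zeta||\nabla u|\,.
\]
\end{lemma}

\begin{proof}
Choose $\delta_0\le1/2$ so that $-\sign(s)W'(s)\ge c(1-|s|)$ for $1-\delta_0\le|s|\le1$, and let
\[
  \gamma(s)=-\sign(s)\min\bigl\{1-|s|,\ \delta|s|/(1-\delta)\bigr\}\,.
\]
Then $|\gamma|\le\delta$ and $\gamma'\ge-2\delta$. For $|s|>1-\delta$ we have $\gamma'=1$ and
$\gamma^2\ge cW$. Considering $|s|\ge1-\delta_0$ and $|s|\le1-\delta_0$ separately, we see that
$\gamma W'\ge c\gamma^2-C\delta W$ on $[-1,1]$. Multiplying the definition of $f$ by
$\zeta\gamma(u)$ gives
\[
  \int\zeta\bigl(\eps\gamma'(u)\phi(x,\nabla u)^2+\eps^{-1}\gamma(u)W'(u)\bigr)
  =\int\zeta f\gamma(u)-\eps\int\gamma(u)\nabla\zeta\bullet\nabla_p\Phi(x,\nabla u)\,.
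\]
The claim follows from $|f\gamma|\le\tfrac c2\eps^{-1}\gamma^2+C\eps f^2$.
\end{proof}

\begin{miniremark}\label{mr:modica}
We shall use the anisotropic Modica inequality \cite[Theorem 1.1]{CFV14}: if $\phi$ does not depend
on $x$ and $v:\R^{n+1}\to[-1,1]$ is a weak solution of $\Delta_\phi v=W'(v)$, then
$\Phi(\nabla v)\le W(v)$.
\end{miniremark}

\begin{lemma}\label{lem:discrepancy}
If $\eps_j\to0$ and $\sup_j\int_U(e_j+f_j^2/\eps_j)<\infty$, then $\xi_j^+\to0$ in $L^1_\loc(U)$.
\end{lemma}

\begin{proof}
Fix $0<\delta\le\delta_0$. We claim that there is $N\ge2$ such that
\begin{equation}\label{eq:local}
  \int_{\oball x\eps\cap\{|u|\le1-\delta\}}\xi^+
  \le\delta\int_{\oball x{2\eps}}e+N\eps\int_{\oball x{N\eps}}f^2
\end{equation}
for all $u$, whenever $\eps\le1/N$ and $\oball x{N\eps}\subseteq U$.

Suppose this fails for every integer $N$. Rescaling by $\eps$ we obtain functions $v_N$ on
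$\oball0N$ that violate \eqref{eq:local} with $x=0$ and $\eps=1$. We denote their associated
quantities by $\tilde e_N$, $\tilde\xi_N$, $\tilde f_N$. Along a subsequence the rescaled norms
converge to a norm $\phi_\infty$ independent of $x$. By Caccioppoli's inequality the left side of
\eqref{eq:local} is at most $C(1+\int_{\oball02}\tilde f_N^2)$, so
$\int_{\oball0N}\tilde f_N^2\to0$. By \eqref{eq:H2} a subsequence of $v_N$ converges in
$W^{1,2}_\loc$ to an entire solution of $\Delta_{\phi_\infty}v=W'(v)$. Hence the left side of
\eqref{eq:local} tends to zero by \ref{mr:modica}, and so $\int_{\oball02}\tilde e_N\to0$. In
particular the measure of $\oball01\cap\{|v_N|\le1-\delta\}$ tends to zero. The inequalities of
H\"older and Sobolev, \eqref{eq:H2} and $(W')^2\le CW$ now give
\[
  \int_{\oball01\cap\{|v_N|\le1-\delta\}}\tilde\xi_N^+
  \le o(1)\,\|\nabla v_N\|^2_{W^{1,2}(\oball01)}
  \le o(1)\int_{\oball02}(\tilde e_N+\tilde f_N^2)\,.
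\]
This contradicts the choice of $v_N$ and proves the claim.

Let $K\subseteq U$ be compact. We integrate \eqref{eq:local} over all $x$ within distance $\eps_j$
of $K$, apply Fubini's theorem, and add the estimate of \ref{lem:tail}. Since
$\eps_j\int_Uf_j^2\to0$ and $\eps_j\nabla u_j\to0$ in $L^2(U)$, we get
$\limsup_j\int_K\xi_j^+\le C\delta\sup_j\int_Ue_j$. Finally we let $\delta\to0$.
\end{proof}

\begin{theorem}\label{thm:slice}
Suppose
\begin{gather*}
  \eps_j\to0\,,\quad\sup\nolimits_j\int_U(e_j+f_j^2/\eps_j)<\infty\,,\quad e_j\LM^{n+1}\to\mu\,,
  \quad u_j\to2\chi_E-1\ \text{in $L^1_\loc(U)$}\,,\\
  \text{$\mu$ is concentrated on a Borel set of locally finite $\HM^n$ measure}\,.
\end{gather*}
Then the following statements hold.
\begin{enumerate}
\item\label{sl:equi} $\xi_j\to0$ in $L^1_\loc(U)$.
\item\label{sl:int} $\mu=\sigma\|V_\phi\|$ for an integral $n$-varifold $V$. Up to $\HM^n$ null
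  sets, its multiplicity is odd on $\partial^*E$ and even elsewhere.
\item\label{sl:h} $V$ has a mean $\phi$-curvature $\bh$ parallel to its normal $\nu$, and
  $\int\phi(x,\bh)^2\ud\mu\le\liminf_j\int_Uf_j^2/\eps_j$.
\item\label{sl:lsc} If $0\le\zeta\in\cnt1_c(U)$, and $b_j>0$ equals $\beta(x,\nabla u_j)$ on
  $\{\nabla u_j\ne0\}$, then
  \[
    \limsup_{j\to\infty}\int\frac1{b_j}\Bigl(f_j\nabla\zeta\bullet\nabla_p\Phi(x,\nabla u_j)
    -\zeta\frac{f_j^2}{\eps_j}\Bigr)
    \le\int\frac{\nabla\zeta\bullet\nabla_p\Phi(x,\bh)-\zeta\,\phi(x,\bh)^2}{\beta(x,\nu)}\ud\mu\,.
  \]
\end{enumerate}
\end{theorem}

\begin{proof}
The objects $V$ and $\bh$ are determined by $\mu$, so we may pass to subsequences freely.

\emph{Step 1: rectifiability and equipartition.} Define the stress tensor
\[
  B_j=e_j\mathbf 1-\eps_j\nabla u_j\otimes\nabla_p\Phi(x,\nabla u_j)\,.
\]
Multiplying $f_j$ by $X\bullet\nabla u_j$ and integrating by parts we get
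\begin{equation}\label{eq:stress}
  \int B_j\bullet\Der X+\eps_j(\nabla_x\Phi)(x,\nabla u_j)\bullet X=-\int f_j\nabla u_j\bullet X
  \qquad\text{for $X\in\cnt1_c(U,\R^{n+1})$}\,.
\end{equation}
In particular $\Div B_j$ is bounded in $L^1(U)$.

Let $m_j$ be the image of the measure $\eps_j\phi(x,\nabla u_j)^2\LM^{n+1}=(e_j+\xi_j)\LM^{n+1}$
under the map $x\mapsto(x,\nabla u_j(x)^\perp)\in U\times\Gr$, and assume $m_j\to m$. By
\ref{lem:discrepancy} we have $\|m\|\le\mu$. So $m=\mu\otimes m_x$, where the measures $m_x$ on
$\Gr$ have mass at most one. The measures $B_j\LM^{n+1}$ converge to $B\mu$, where
\[
  B(x)=\mathbf 1-\int P(x,T)\ud m_x(T)\,,
\]
and $\Div(B\mu)$ is a Radon measure.

We argue as in \cite[Theorem 1.3]{DDG}. If $B(x)v=0$ and $v\ne0$, then \eqref{eq:P} gives
\[
  \phi(x,v)\le\int\phi(x,P(x,T)v)\ud m_x(T)\le\phi(x,v)\,,
\]
which forces $m_x$ to be the unit Dirac mass at $v^\perp$. Hence $B(x)$ has rank at least $n$. Since
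$\mu$ is concentrated on a set of locally finite $\HM^n$ measure, the upper $n$-density of $|B|\mu$
is positive $\mu$ almost everywhere; cf.~\cite[2.10.19(1)]{Fed}. Theorem \ref{thm:ADHR} shows that
$\mu=\vartheta\,\HM^n\restrict M$ for a countably $n$-rectifiable set $M$ and a positive function
$\vartheta$. Let $\nu$ be the unit normal of $M$. Lemma \ref{lem:tangent}, applied to the rows of
$B$, gives $B\nu=0$ at $\mu$ almost all points. Therefore $m_x$ is the unit Dirac mass at
$\nu(x)^\perp$. In particular $\|m\|=\mu$, so $\xi_j\LM^{n+1}\to0$ weakly. Together with
\ref{lem:discrepancy} this proves \ref{sl:equi}.

\emph{Step 2: blow-up.} Let $G(s)=\int_{-1}^s\sqrt{2W}$. From $|\nabla G(u_j)|\le Ce_j$ we see that
$E$ has finite perimeter in $U$ and $\HM^n(\partial^*E\smallsetminus M)=0$. Assume
$\eps_j^{-1}f_j^2\LM^{n+1}\to\alpha$. Then $\HM^n$ almost every $x_0\in M$ has the following three
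properties.
\begin{itemize}[itemsep=1pt,topsep=3pt]
\item The blow-up of $m$ at $x_0$ is the plane $\nu(x_0)^\perp$ with density
  $\vartheta_0=\vartheta(x_0)$.
\item The upper $n$-density of $\alpha$ at $x_0$ is finite.
\item The blow-up of $E$ is a half-space bounded by $\nu(x_0)^\perp$ if $x_0\in\partial^*E$, and is
  $\varnothing$ or $\R^{n+1}$ otherwise.
\end{itemize}
Fix such a point, set $\lambda=\phi(x_0,\nu(x_0))$, and use coordinates $(x',y)\in\R^n\times\R$ in
which $\nu(x_0)^\perp=\{y=0\}$. Rescaling by $\rho$ multiplies $\int e$ by $\rho^{-n}$ and
$\int f^2/\eps$ by $\rho^{2-n}$. So a diagonal sequence of rescalings, still denoted by $u_j$ and
$\eps_j$, has norms converging to $\phi(x_0,\cdot)$ and satisfies in $\oball03$
\begin{gather*}
  \eps_j\to0\,,\qquad e_j\LM^{n+1}\to\vartheta_0\HM^n\restrict\{y=0\}\,,\\
  f_j^2/\eps_j+|\xi_j|+\eps_j|\nabla_{x'}u_j|^2+|u_j-\bar u|\to0\quad\text{in $L^1$}\,.
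\end{gather*}
Here $\bar u$ equals a constant $u_\pm\in\{-1,1\}$ on $\{\pm y>0\}$, and $u_+\ne u_-$ exactly when
$x_0\in\partial^*E$. Both $\eps_j\lambda^2(\partial_yu_j)^2$ and $2W(u_j)/\eps_j$ differ from $e_j$
by functions tending to zero in $L^1$. The same is then true of their geometric mean. Thus
\begin{equation}\label{eq:1d}
  \bigl|\eps_j\lambda^2(\partial_yu_j)^2-2W(u_j)/\eps_j\bigr|
  +\bigl|e_j-\lambda|\partial_yG(u_j)|\bigr|\to0\qquad\text{in $L^1(\oball02)$}\,.
\end{equation}

Let $D$ be the unit ball of $\R^n$. Choose $\chi\in\cnt1_c((-1,1))$ with $0\le\chi\le1$ and $\chi=1$
on $[-\frac12,\frac12]$, and set $h_j(x')=\int\chi(y)e_j(x',y)\ud y$. The first $n$ rows of
$B_j-e_j\mathbf 1$ are bounded by $C\eps_j|\nabla_{x'}u_j||\nabla u_j|$, so they tend to zero in
$L^1(\oball02)$. We test \eqref{eq:stress} with fields $\chi(y)(X'(x'),0)$ and find that $h_j$
satisfies the hypotheses of \ref{lem:constancy}. Hence $h_j\to\vartheta_0$ in measure on $D$.

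\emph{Step 3: counting transitions on a line.} Fix $0<\delta\le\delta_0$. By \eqref{eq:H2} and
\ref{lem:tail},
\[
  \limsup_j\int_{\oball02}\eps_j^3|\Der^2u_j|^2\le C\vartheta_0\,,\qquad
  \limsup_j\int_{\oball02\cap\{|u_j|\ge1-\delta\}}e_j\le C\vartheta_0\delta\,.
\]
By Fubini's theorem and Chebyshev's inequality there are points $x_j'\in D$ and a constant $C_1$,
independent of $\delta$, with the following properties on the segment $\{x_j'\}\times(-1,1)$, where
we write $v_j=u_j(x_j',\cdot)$. The integrals of $|v_j-\bar u|$ and of the left side of
\eqref{eq:1d} tend to zero, and
\[
  \int e_j\to\vartheta_0\,,\qquad\int_{\{|y|\ge1/2\}}e_j\to0\,.
\]
Moreover, for large $j$ we have $v_j\in W^{2,2}$ and
\[
  \int\eps_j^3|v_j''|^2\le C_1\,,\qquad\int_{\{|v_j|\ge1-\delta\}}e_j\le C_1\delta\,.
\]
The variation of $G(v_j)$ on $\{|y|\ge1/2\}$ tends to zero, so $v_j\to\bar u$ uniformly there.

We claim that $v_j'\ne0$ on $\{|v_j|\le1-\delta\}$ for large $j$. Suppose that $v_j'(y_j)=0$ and
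$|v_j(y_j)|\le1-\delta$ for infinitely many $j$. Then $|y_j|<1/2$ for large $j$, and the function
$\tilde v(s)=v_j(y_j+\eps_js)$ satisfies $\int|\tilde v''|^2\le C_1$. Hence
$\tilde v'(s)^2\le C_1|s|$. So $2W(\tilde v)-\lambda^2\tilde v'^2\ge c$ on $[-c,c]$ for some $c>0$
independent of $j$. This contradicts the convergence of the first term of \eqref{eq:1d} on the
segment.

Consequently $\{|v_j|<1-\delta\}$ consists of finitely many intervals, say $N_j$, and $v_j$ maps
each of them monotonically onto $(-1+\delta,1-\delta)$. The number $N_j$ is odd exactly when
$u_+\ne u_-$. The second term of \eqref{eq:1d} gives
\[
  \limsup_j\bigl|\vartheta_0-N_j\lambda\bigl(G(1-\delta)-G(-1+\delta)\bigr)\bigr|\le C_1\delta\,.
\]
Letting $\delta\to0$ we see that $\vartheta_0/(\sigma\lambda)$ is an integer of the required parity.
This proves \ref{sl:int}, and $m=\sigma V_\phi$.

\emph{Step 4: mean curvature.} We return to the original sequence. On $\{\nabla u_j\ne0\}$ set
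\[
  \bh_j=\frac{f_j\nabla u_j}{\eps_j\phi(x,\nabla u_j)^2}\,.
\]
The map $\nabla_p\Phi(x,\cdot)$ is odd and homogeneous of degree one, that is, linear on every line
through the origin. Therefore, as measures on $\{\nabla u_j\ne0\}$,
\begin{equation}\label{eq:hj}
  \begin{gathered}
  \bh_j\|m_j\|=f_j\nabla u_j\,\LM^{n+1}\,,\qquad
  \phi(x,\bh_j)^2\|m_j\|=\eps_j^{-1}f_j^2\,\LM^{n+1}\,,\\
  \nabla_p\Phi(x,\bh_j)\|m_j\|=f_j\nabla_p\Phi(x,\nabla u_j)\,\LM^{n+1}\,.
  \end{gathered}
\end{equation}
Let $\pi_j$ be the image of $\|m_j\|$ under $x\mapsto(x,\nabla u_j^\perp,\bh_j)$. These measures are
concentrated on the closed set $\{(x,T,h):h\in T^\perp\}$ and have bounded second moments in $h$.
By Step 1 a subsequence converges to $\mu\otimes\delta_{\nu(x)^\perp}\otimes\pi_x$, where $\pi_x$ is
a probability measure on the line $\R\nu(x)$. Integrals of continuous functions with compact support
in $x$ and at most linear growth in $h$ converge. Integrals of non-negative continuous functions are
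lower semicontinuous.

Let $\bh(x)\in\R\nu(x)$ be the barycentre of $\pi_x$. Passing to the limit in \eqref{eq:stress} we
obtain $\sigma\,\delta_\phi V(X)=-\int\bh\bullet X\ud\mu$, so $\bh$ is the mean $\phi$-curvature of
$V$. Linearity on $\R\nu(x)$ and Jensen's inequality give
\[
  \int\nabla_p\Phi(x,h)\ud\pi_x(h)=\nabla_p\Phi(x,\bh(x))\,,\qquad
  \int\phi(x,h)^2\ud\pi_x(h)\ge\phi(x,\bh(x))^2\,.
\]
The function $\beta$ is continuous on $U\times\Gr$, and the integrand on the left side of
\ref{sl:lsc} is non-positive on $\{\nabla u_j=0\}$. Hence \ref{sl:h} and \ref{sl:lsc} follow from
\eqref{eq:hj}.
\end{proof}

\section{Brakke's inequality}

We now use Theorem \ref{main:density} to verify the last hypothesis of Theorem \ref{thm:slice} at
almost every time. The compactness argument and the passage from time slices to Brakke's inequality
follow the scheme of \cite{Ilm}. For isotropic flows, identities such as
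\ref{main:flow}\ref{it:transport} were obtained in \cite{ST}.

\subsection*{Proof of Theorem \ref{main:flow}}

\emph{Step 1: compactness.} If $0\le\zeta\in\cnt2_c(\Omega\times I)$, then
$|\nabla\zeta|^2\le C_\zeta\,\zeta$. Denote the last integral in \eqref{eq:energy}, for $u=u_j$, by
$\mathcal B_j(t)$. Young's inequality and the energy bound give
\begin{equation}\label{eq:Bupper}
  \mathcal B_j(t)\le C-\frac1{2\Lambda}\int\zeta f_j^2/\eps_j\,,
\end{equation}
with $C$ independent of $j$ and $t$. Hence, if $U\Subset\Omega$ is open and $J\subseteq I$ is a
compact interval,
\begin{equation}\label{eq:dissipation}
  \sup_j\int_J\mathcal D_j(t)\ud t<\infty\,,\qquad\text{where}\quad
  \mathcal D_j(t)=\int_Uf_j(\cdot,t)^2/\eps_j\,.
\end{equation}
Moreover, for $0\le\zeta\in\cnt2_c(\Omega)$ the functions $t\mapsto\mu^j_t(\zeta)$ have uniformly
bounded variation on $J$. Helly's theorem and a diagonal argument give a subsequence such that
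$\mu^j_t\to\mu_t$ for every $t$. Then $\mu^j_t\ud t\to\mu$ as well.

With $G$ as in the proof of \ref{thm:slice} we have
\begin{equation}\label{eq:G}
  |\nabla G(u_j)|\le Ce_j\,,\qquad|\partial_tG(u_j)|\le Ce_j^{1/2}(f_j^2/\eps_j)^{1/2}\,.
\end{equation}
So the maps $t\mapsto G(u_j(\cdot,t))$ are locally bounded in $BV_\loc(\Omega)$ and locally
uniformly H\"older continuous into $L^1_\loc(\Omega)$. Since $W(u_j(\cdot,t))\to0$ in $L^1_\loc$,
the Arzel\`a--Ascoli theorem completes the proof of \ref{it:conv}.

\emph{Step 2: the support.} Fix $\delta\le\delta_0$ with $C\delta<1$, where $C$ is the constant of
\ref{lem:tail}. Suppose that along a subsequence $z_j\to z\in\Omega\times I$ and
$|u_j(z_j)|\le1-\delta$. Theorem \ref{main:density} gives
$\mu(\Clos\cyl z\rho)\ge c_\delta\rho^{n+2}$ for all $\rho$ as in \ref{it:spt}. In particular
$z\in S$.

Conversely, suppose that a neighbourhood of $z$ misses $\{|u_j|\le1-\delta\}$ for infinitely many
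$j$. We integrate \ref{lem:tail} in time and use \eqref{eq:dissipation}. This gives
$\mu(\zeta)\le C\delta\mu(\zeta)$ for all $0\le\zeta\in\cnt1_c$ supported in that neighbourhood, so
$z\notin S$. We have proved \ref{it:spt}.

\emph{Step 3: Minkowski content.} Let $K\subseteq\Omega$ be compact, let $J\subseteq I$ be a compact
interval, and let $\rho$ be small. Choose a maximal family of pairwise disjoint cylinders
$\Clos\cyl{z_i}\rho$ with $z_i=(x_i,t_i)\in S\cap(K\times J)$. By \ref{it:spt} their number $N_\rho$
satisfies
\[
  \limsup_{\rho\to0}N_\rho\,\rho^{n+2}\le C\mu(K\times J)\,.
\]
Every $(x,t)\in S\cap(K\times J)$ has $|x-x_i|\le2\rho$ and $|t-t_i|\le\rho^2$ for some $i$.
Therefore
\[
  \int_J\LM^{n+1}\bigl(\{x:\dist(x,S_t\cap K)<\rho\}\bigr)\ud t\le CN_\rho\,\rho^{n+3}\,.
\]
Let $\mathscr M^n_*$ be the lower Minkowski content. Fatou's lemma yields
\[
  \int_J\mathscr M^n_*(S_t\cap K)\ud t\le C\int_J\mu_t(K)\ud t\,.
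\]
The interval $J$ is arbitrary, and $\HM^n\le C\mathscr M^n_*$ on compact sets;
cf.~\cite[p.~79]{Mat}. So for almost all $t$ we have $\HM^n(S_t\cap K)\le C\mu_t(K)$ for every
finite union $K\subseteq\Omega$ of closed dyadic cubes. The inequality extends to open sets and then
to Borel sets. Since $\mu$ vanishes outside $S$, we conclude that
\begin{equation}\label{eq:St}
  \HM^n\restrict S_t\le C\mu_t\quad\text{and}\quad\mu_t(\Omega\smallsetminus S_t)=0
  \qquad\text{for almost all $t$}\,.
\end{equation}

\emph{Step 4: time slices.} Let $U$ run through a countable exhaustion of $\Omega$ by open sets
$U\Subset\Omega$. For almost all $t$ we have \eqref{eq:St} and $u_j(\cdot,t)\in W^{2,2}_\loc$ for
all $j$. For almost all $t$ also $\liminf_j\mathcal D_j(t)<\infty$ for every $U$, by
\eqref{eq:dissipation} and Fatou's lemma. At such a time Theorem \ref{thm:slice} applies in $U$ to
every subsequence along which $\mathcal D_j(t)$ is bounded. The resulting $V_t$, $\nu$ and $\bh$
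depend only on $\mu_t$. They are obtained from it by blow-up and by differentiation of measures, so
$\nu^\perp$ and $\bh$ may be taken to be Borel functions of $(x,t)$. Statement \ref{it:int} now
follows from \ref{thm:slice}\ref{sl:int}\ref{sl:h}, \eqref{eq:dissipation} and \eqref{eq:St}.

\emph{Step 5: Brakke's inequality and equipartition.} Let $\zeta$ be as in \ref{it:brakke} and choose
$U$ with $\spt\zeta\subseteq U\times I$. Let $\mathcal B(t)$ be the right side of
\ref{thm:slice}\ref{sl:lsc} for $\mu_t$ and $\zeta(\cdot,t)$. For $s>0$ and almost all $t$,
\[
  \limsup_j\bigl(\mathcal B_j(t)-s\mathcal D_j(t)\bigr)\le\mathcal B(t)\,.
\]
Indeed, if the left side is not $-\infty$, then \eqref{eq:Bupper} shows that $\mathcal D_j(t)$ is
bounded along a subsequence realizing it, and \ref{thm:slice}\ref{sl:lsc} applies. By
\eqref{eq:Bupper} we may use Fatou's lemma, and \eqref{eq:dissipation} gives
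\[
  \limsup_j\int_{t_1}^{t_2}\mathcal B_j\ud t\le\int_{t_1}^{t_2}\mathcal B\ud t+Cs\,.
\]
We let $s\to0$ and integrate \eqref{eq:energy} to obtain \ref{it:brakke}. The same argument with
$\int\zeta|\xi_j|$ in place of $\mathcal B_j$, zero in place of $\mathcal B$, and
\ref{thm:slice}\ref{sl:equi} in place of \ref{thm:slice}\ref{sl:lsc} proves \ref{it:equi}.

\emph{Step 6: motion of the phases.} Let $E\subseteq\Omega\times I$ be the set with slices $E_t$.
By \eqref{eq:G} and \eqref{eq:dissipation} it has locally finite perimeter in space-time. Moreover,
each derivative of $\chi_E$, tested with a function $\zeta$ supported in a fixed compact set, is
bounded by $C\mu(\zeta^2)^{1/2}$. Hence the perimeter measure of $E$ is absolutely continuous with
respect to $\mu$.

By \ref{it:brakke} the distribution $\partial_t\mu+\Div(\bv\mu)$ is non-positive, so it is a Radon
measure. We apply \ref{lem:tangent} to countably many $\cnt1$-hypersurfaces covering almost all of
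$\partial^*E$. It shows that $(\bv,1)$ is tangent to $\partial^*E$ at $\HM^{n+1}$ almost all of its
points. This means that $\partial_t\chi_E+\bv\bullet\nabla\chi_E=0$ as measures. Since
$t\mapsto\chi_{E_t}$ is continuous in $L^1_\loc$, statement \ref{it:transport} follows. \qed

\subsection*{Proof of Corollary \ref{main:critical}}

By \ref{rem:solutions} the functions $u_j$ are time-independent solutions of \eqref{eq:AC} with
$\beta=1$, so Theorem \ref{main:flow} applies. Here $\mu_t$ and $V_t=V$ do not depend on $t$, and
$S_t=\spt\|V\|$. Since $f_j=0$, Theorem \ref{thm:slice}\ref{sl:h} gives $\bh=0$. \qed

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{1pt}

\bibitem{AGHMS} M. Alfaro, H. Garcke, D. Hilhorst, H. Matano, R. Sch\"atzle, Motion by anisotropic
mean curvature as sharp interface limit of an inhomogeneous and anisotropic Allen--Cahn equation,
\emph{Proc. Roy. Soc. Edinburgh Sect. A} 140 (2010).

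\bibitem{All74} W. K. Allard, A characterization of the area integrand, \emph{Symposia Mathematica}
XIV (1974).

\bibitem{All86} W. K. Allard, An integrality theorem and a regularity theorem for surfaces whose
first variation with respect to a parametric elliptic integrand is controlled, \emph{Proc. Sympos.
Pure Math.} 44 (1986).

\bibitem{ADMS} C. A. Antonini, A. De Rosa, M. Morini, S. Stuvard, Elliptic regularization for
anisotropic mean curvature flow, arXiv:2611.27789.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, Dimensional estimates and
rectifiability for measures satisfying linear PDE constraints, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{BCS} D. Bao, S.-S. Chern, Z. Shen, \emph{An introduction to Riemann--Finsler geometry},
Springer, 2000.

\bibitem{BP} G. Bellettini, M. Paolini, Anisotropic motion by mean curvature in the context of
Finsler geometry, \emph{Hokkaido Math. J.} 25 (1996).

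\bibitem{Chen} X. Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation,
\emph{J. Differential Geom.} 44 (1996).

\bibitem{CFV14} M. Cozzi, A. Farina, E. Valdinoci, Gradient bounds and rigidity results for
singular, degenerate, anisotropic partial differential equations, \emph{Comm. Math. Phys.} 331
(2014).

\bibitem{CFV16} M. Cozzi, A. Farina, E. Valdinoci, Monotonicity formulae and classification results
for singular, degenerate, anisotropic PDEs, \emph{Adv. Math.} 293 (2016).

\bibitem{CKS} M. G. Crandall, M. Kocan, A. \'Swi\k{e}ch, $L^p$-theory for fully nonlinear uniformly
parabolic equations, \emph{Comm. Partial Differential Equations} 25 (2000).

\bibitem{DDG} G. De Philippis, A. De Rosa, F. Ghiraldin, Rectifiability of varifolds with locally
bounded first variation with respect to anisotropic surface energies, \emph{Comm. Pure Appl. Math.}
71 (2018).

\bibitem{DGPR} G. De Philippis, L. Gennaioli, A. Pigati, F. Rindler, Scale-invariant bounds on thin
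sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon inequality,
arXiv:2609.34573.

\bibitem{DFT} A. De Rosa, B. Firester, R. Tsiamis, Regularity of varifolds with bounded anisotropic
first variation, arXiv:2609.20459.

\bibitem{DP} A. De Rosa, A. Pigati, Anisotropic min-max via phase transitions, preprint.

\bibitem{ES} C. M. Elliott, R. Sch\"atzle, The limit of the fully anisotropic double-obstacle
Allen--Cahn equation in the nonsmooth case, \emph{SIAM J. Math. Anal.} 28 (1997).

\bibitem{ESS} L. C. Evans, H. M. Soner, P. E. Souganidis, Phase transitions and generalized motion
by mean curvature, \emph{Comm. Pure Appl. Math.} 45 (1992).

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FT} B. Firester, R. Tsiamis, The anisotropic Michael--Simon inequality, arXiv:2608.31164.

\bibitem{GOS} Y. Giga, T. Ohtsuka, R. Sch\"atzle, On a uniform approximation of motion by
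anisotropic curvature by the Allen--Cahn equations, \emph{Interfaces Free Bound.} 8 (2006).

\bibitem{HT} J. E. Hutchinson, Y. Tonegawa, Convergence of phase interfaces in the van der
Waals--Cahn--Hilliard theory, \emph{Calc. Var. Partial Differential Equations} 10 (2000).

\bibitem{Ilm} T. Ilmanen, Convergence of the Allen--Cahn equation to Brakke's motion by mean
curvature, \emph{J. Differential Geom.} 38 (1993).

\bibitem{KS} S. Kolasi\'nski, M. Santilli, Quadratic flatness and regularity for codimension-one
varifolds with bounded anisotropic first variation, arXiv preprint, July 2025.

\bibitem{LSU} T. Laux, K. Stinson, C. Ullrich, Diffuse-interface approximation and weak--strong
uniqueness of anisotropic mean curvature flow, \emph{European J. Appl. Math.} 36 (2025).

\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge
University Press, 1995.

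\bibitem{RS} M. R\"oger, R. Sch\"atzle, On a modified conjecture of De Giorgi, \emph{Math. Z.} 254
(2006).

\bibitem{Sav} O. Savin, Regularity of flat level sets in phase transitions, \emph{Ann. of Math.} 169
(2009).

\bibitem{Son} H. M. Soner, Ginzburg--Landau equation and motion by mean curvature, I and II,
\emph{J. Geom. Anal.} 7 (1997).

\bibitem{ST} S. Stuvard, Y. Tonegawa, On the existence of canonical multi-phase Brakke flows,
\emph{Adv. Calc. Var.} 17 (2024).

\bibitem{Ton} Y. Tonegawa, Integrality of varifolds in the singular limit of reaction-diffusion
equations, \emph{Hiroshima Math. J.} 33 (2003).

\bibitem{Tso} K. Tso, On an Aleksandrov--Bakel'man type maximum principle for second-order parabolic
equations, \emph{Comm. Partial Differential Equations} 10 (1985).

\end{thebibliography}

\end{document}
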